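# Graphs of maximum degree four have bounded slope number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of maximum degree four has a straight-line drawing with a bounded number of slopes. This answers a question of Barát, Matoušek and Wood, and disproves a conjecture stated by Pálvölgyi. Graphs of maximum degree five are known to have unbounded slope number, so this determines for which maximum degrees the slope number is bounded.

## 1 Introduction

In a *straight-line drawing* of a graph, the vertices are distinct points of the plane and the edges are segments. Edges may cross, but an edge contains no vertex other than its ends. Following Wade and Chu [21], the *slope number* of a graph is the least number of slopes in such a drawing.

Bounded degree does not imply bounded slope number. Counterexamples of maximum degree five were found by Pach and Pálvölgyi [14] and by Barát, Matoušek and Wood [1]. For maximum degree three, five slopes suffice [8], and in fact four [13].

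The remaining case was raised in [1] and in [5, Open Problem 1]. Pilatte [16] recalls it as open in his study of drawings with prescribed slopes, and Pálvölgyi [15, Conjecture 5.1] conjectured that the slope number is unbounded for maximum degree four. The constant upper bounds that we know of in the literature need a further hypothesis, such as planarity [9] or bounded bandwidth [5]. Our result is the following.

**Theorem 1.1.** *There is a constant $C$ such that every graph of maximum degree at most four has a straight-line drawing with at most $C$ slopes.*

**Corollary 1.2.** *The graphs of maximum degree $\Delta$ have bounded slope number if and only if $\Delta\le4$.*

The slopes depend on the graph, and we make no attempt to estimate $C$. The paper is organised as follows.

- **Section 3** deduces Theorem 1.1 from two propositions.
- **Section 4** treats graphs in which the edges impose no redundant constraint. The key ingredient is a decomposition into paths that can be drawn as a spiral.
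- **Section 5** treats overconstrained subgraphs of large treewidth. The redundancy is confined to three small subgraphs whose paths are drawn straight.

Several tools come from earlier work. Viewing slopes as a linear system is the theory of parallel redrawings [22], and perturbing a degenerate solution is in the spirit of Tay's proof of Laman's theorem [19]. Our rerouting arguments follow Tutte's method for non-separating cycles [20]. Tree-partitions were applied to slope numbers in [5], and $K_4$-minors of logarithmic size were studied in [6].

## 2 Notations and terminology

Constants in $O(\cdot)$ are absolute. For a set $Y$ of vertices, $d(Y)$ is the number of edges leaving $Y$. Words such as *connected* or *treewidth*, applied to $Y$, refer to the induced subgraph.

A graph is *sparse* if every set $Y$ of at least two vertices spans at most $2|Y|-3$ edges. A *circuit* is a minimal set violating this. In a graph of maximum degree four, a circuit $Y$ spans exactly $2|Y|-2$ edges and induces minimum degree at least three.

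A *strip* is a list of distinct vertices $v_1,\dots,v_m$ with all the edges $v_iv_{i+1}$ and $v_iv_{i+2}$. A $TK_4$ is a subdivision $B$ of $K_4$. It has four *corners*, six *sides* and $|B|$ edges.

A *configuration* assigns a point $p_v$ to each vertex $v$. An edge $uv$ is *collapsed* if $p_u=p_v$. Once $uv$ has been given a slope, its *equation* is the linear equation saying that $p_v-p_u$ is zero or has that slope. Homotheties include translations. Numbers are *generic* if they are algebraically independent over the numbers chosen before them.

**Fact 2.1.** We use the following known results.

1. (Laman [10]) If a graph is sparse and $p$ is generic, the edge equations for the slopes of $p$ are linearly independent.
2. (Rado [17]) Generic vectors $a_e$ of subspaces $A_e$ are linearly independent if $\dim\sum_{e\in F}A_e\ge|F|$ for every set $F$ of indices.
3. (Ding and Oporowski [4]) A graph of degree and treewidth $O(1)$ can be mapped to a rooted tree of degree $O(1)$, with $O(1)$ vertices per node, so that adjacent vertices go to equal or adjacent nodes. By adding edges first, we can send any $O(1)$ given vertices to the root.
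4. (Reed [18], see also [7]) For every $w$, a graph of large enough treewidth has a set $W$ of $w$ vertices with $d(Y)\ge\min(|W\cap Y|,|W\setminus Y|)$ for all $Y$.
5. (Marx [12], see [2, §8.2]) Given vertices $x\ne s$, there are at most $4^j$ maximal connected sets $Y$ with $x\in Y$, $s\notin Y$ and $d(Y)\le j$.
6. ([3, §7.3]) A graph with at least three vertices and no $TK_4$ is a spanning subgraph of a 2-tree.

**Lemma 2.2.** *Consider a homogeneous linear system and a linear form $\varphi$, both depending rationally on parameters. Suppose that, for one value of the parameters, the equations are independent and $\varphi$ is non-zero on some solution. Then the same holds for generic values. Moreover, the solution space varies continuously near the given value.*

*Proof.* The hypothesis says that a certain minor is non-zero. Continuity follows from Cramer's rule. ∎

**Lemma 2.3.** *Let $P$ be a non-zero polynomial in several points or scalars, of degree at most $k$ in each of them. Give each a list of $(k+1)^2$ values on which no non-zero polynomial of degree at most $k$ vanishes identically. Then $P\ne0$ for some choice from the lists.*

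*Proof.* Substitute one variable at a time, keeping the polynomial non-zero. ∎

## 3 Proof of the main theorem

### 3.1 Motivation

A configuration of $n$ vertices has $2n$ coordinates, and each edge imposes one equation. Homotheties preserve slopes, so a 4-regular graph has three equations too many.

There are two difficulties. First, even in a sparse graph, we must keep all pairs of vertices apart with only $O(1)$ slopes. Second, the slopes on a circuit must satisfy an exact relation, like the one for $K_4$ in [16, §3.4]. A graph may have many circuits, so we cannot spend a new slope on each. The next two propositions deal with these difficulties in turn.

**Proposition 3.1.** *The edges of a sparse graph of maximum degree four can be coloured with $O(1)$ colours so that the following holds when the colours receive generic slopes. The edge equations are independent. In a generic solution, the vertices are distinct and none lies on the line of a non-incident edge.*

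By Lemma 2.2, any refinement of the colouring has the same property.

**Definition 3.2.** A *block* is a 4-regular graph $H$ with a distinguished vertex $z$, its *apex*, such that:

- $d(Y)\ge6$ whenever $2\le|Y|\le|V(H)|-2$;
- $H$ has no strip on 201 vertices;
- $H-z$ has treewidth at least $k_0$, a constant fixed in Section 5.

**Proposition 3.3.** *Given a countable field $F\subset\mathbb R$, any finite collection of blocks has drawings, with $O(1)$ slopes in total, with the following properties.*

1. *The slopes of the edges at the apexes are transcendental over $F$. None of them is the slope of $p_w-p_z$ for a vertex $w$ at distance at least two from its apex $z$.*
2. *Given any four lines parallel to the four edges at an apex $z$, some solution of the edge equations of $H-z$ puts the neighbours of $z$ on these respective lines.*

We postpone both proofs to Sections 4 and 5.

### 3.2 Expanding vertices

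**Lemma 3.4.** *Let a graph be drawn with $s\ge2$ slopes, and let $O$ be a set of its vertices. Suppose that each $o\in O$ has a* frame, *a non-empty set of neighbours outside $O$. Suppose that the figures formed by the vertices $o$ and their frames fall into $s^{O(1)}$ homothety classes.*

*Replace each $o$ by a graph $Y_o$ of treewidth $O(1)$. Replace the edges from $o$ to its frame by $O(1)$ edges from $Y_o$ to the frame. Reattach every other edge at $o$ to a vertex of $Y_o$, called a* terminal. *Assume that either $Y_o$ has only one terminal, or no two of these edges share one.*

*If all degrees are at most four, the new graph has a drawing with $s^{O(1)}$ slopes.*

*Proof.* Map $Y_o$ to a tree by Fact 2.1(3), sending the terminals and the neighbours of the frame to the root. Let $h(x)$ be the depth of a node $x$. Put $c(\mathrm{root})=0$ and $c(x)=c(\mathrm{parent})+\lambda^{h(x)-1}\gamma_x$. Let $\ell$ be the distance from $o$ to a fixed vertex of its frame. Place a non-terminal $v$, mapped to $x$, at
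$$p_o+\eta\ell\,\big(c(x)+\lambda^{h(x)}\xi_v\big).$$
Place a sole terminal at $p_o$. Otherwise, place each terminal $v$ on its old edge, at distance $\eta\ell\theta_v$ from $p_o$.

The numbers $\lambda,\eta,\theta_v>0$ and the vectors $\gamma_x,\xi_v$ come from one generic pool of size $O(1)$. Sibling nodes use different variables, and so do vertices at equal or adjacent nodes. Each terminal, and each vertex adjacent to a terminal or to the frame, uses a variable that occurs nowhere else in $Y_o$. There are $s^{O(1)}$ slopes, and the points of $Y_o$ are distinct.

For small $\eta$, the only possible defect is a vertex $w\in Y_o$ lying on an edge that meets $Y_o$. If this edge has a non-terminal end in $Y_o$, it has one whose variable differs from that of $w$. Genericity then rules out the defect. The same holds if $w$ is not a terminal and the edge has no such end. In the remaining case, the terminals lie at generic distances on distinct rays from $p_o$, none of which leads to the frame. Again there is no defect. ∎

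### 3.3 Proof of Theorem 1.1

Let $G$ have maximum degree at most four, and let $k$ be a large constant.

**Step 1: removing circuits of small treewidth.** As long as possible, contract a connected set $Y$ of at least two vertices that spans at least $2|Y|-2$ edges and has treewidth at most $k$. Parallel edges are kept and loops are deleted. Degrees stay at most four, and the final graph $\hat G$ is simple.

Each vertex of $\hat G$ comes from a set $Y$ of vertices of $G$ with $d(Y)\le4$. This set has a tree decomposition with bags of size at most $4k+8$, one of which contains all its vertices with outside neighbours. Indeed, by induction, take a decomposition of the last contracted set, replace each vertex by its at most four boundary vertices, and add those of $Y$ to these bags.

Form $G'$ from $G$ by replacing each such $Y$ with $|Y|\ge2$ by two adjacent vertices $t,o$. Here $t$ is a vertex of $Y$ with the most edges leaving $Y$, and it keeps them. The vertex $o$ takes the other edges leaving $Y$. Then $G'$ is simple and has maximum degree at most four. We recover $G$ from $G'$ as in Lemma 3.4, with frames $\{t\}$. The condition on terminals holds by the choice of $t$.

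The image in $\hat G$ of a circuit $X$ of $G'$ is a connected set $\hat X$ that spans at least $2|\hat X|-2$ edges. It therefore has treewidth more than $k$. It induces a minor of $G'[X]$ together with at most two more edges. So every circuit of $G'$ has treewidth at least $k-1$.

**Step 2: shortening strips.** Call a vertex *deep* if it is the middle of a strip on 21 vertices. All four neighbours of a deep vertex lie in that strip, so the strip through it is locally unique. Also, no component of $G'$ is the square of a cycle, as it would contain a circuit of treewidth at most four. Hence the deep vertices induce disjoint strips.

In each such strip $v_1,\dots,v_m$ with $m\ge6$, replace $v_3,\dots,v_{m-2}$ by one vertex $o$, so that $v_1,v_2,o,v_{m-1},v_m$ is a strip. The resulting graph $G''$ has no strip on 100 vertices. In any drawing, the shape of a five-vertex strip is determined by its seven slopes. So Lemma 3.4 lets us pass from $G''$ back to $G'$.

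Let $X$ be a circuit of $G''$. Add to $X$ each new five-vertex strip that it meets in at least two vertices. This adds $O(1)$ vertices, because $d(X)\le4$. Restoring the original strips gives a set that contains a circuit of $G'$ and has treewidth $O(\operatorname{tw}X)$. Thus, for large $k$, every circuit of $G''$ has treewidth at least $k_0$.

**Step 3: drawing $G''$.** Take a maximal family of disjoint circuits of $G''$. The rest of the graph is sparse, and we draw it by Proposition 3.1. Each circuit $X$ becomes a block when we join a new apex to the four vertices of degree three in $G''[X]$.

Split the family into $O(1)$ classes, so that circuits in one class are at distance at least three. We insert one class at a time. Apply Proposition 3.3 to its blocks, with $F$ generated by the coordinates drawn so far, and put the apexes at the origin.

To each edge at an apex, assign a line with its slope. If it stands for an edge of $G''$ to a vertex $q$ already drawn, take the line through $q$. Otherwise take a generic line. By transcendence, these lines contain no other old vertex, and lines assigned to different circuits are distinct.

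Now insert the circuits of the class one by one. Let $p$ be the drawing of the block of $X$, and let $p^0$ be the solution given by Proposition 3.3(2). Draw $X$ as $p^0+Rp$, with $R$ large. By Proposition 3.3(1), its vertices avoid the lines assigned to the other circuits.

After rescaling by $1/R$, the picture tends to $p$, with everything drawn earlier shrinking to the apex. So the new vertices are distinct, none lies on a non-incident edge, and no earlier vertex lies on an edge inside $X$. An edge leaving $X$ lies on an assigned line, which contains only one earlier vertex.

Thus $G''$ has a drawing with $O(1)$ slopes. By Steps 2 and 1, so does $G$. ∎

## 4 Sparse graphs

### 4.1 Motivation

We draw a sequence of paths, alternately almost horizontal and almost vertical. Each path ends on an earlier one that is almost parallel to it. They therefore meet far away, and the next path starts there. This spiral keeps the lines of different paths apart. A small zigzag then separates the vertices within each path.

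The combinatorial difficulty is that no path may run into itself.

### 4.2 Alternating paths

**Definition 4.1.** A *state* is a connected graph with two vertices of degree one, the *tip* $t$ and the *target* $t'$. Every other vertex is either *blank*, of degree four, or *red* or *blue*, of degree two. We require:

- (a) $d(Y)\ge6$ for every set $Y$ of at least two blank vertices;
- (b) $d(Y)\ge4$ for every set $Y$ that avoids $t$ and $t'$, contains a blank vertex, and does not contain both colours.

**Lemma 4.2.** *In a state with a blank vertex, there is a path $R$ from $t$ to a red vertex $h$, with no other red vertex, such that the following operation gives a state. Paint the blank vertices of $R$ red, delete the edges of $R$ and the isolated vertices, and make $h$ the tip.*

*Proof.* A *scheme* consists of a set of *nodes* and a partition of the edges into trails. The nodes are $t'$, one red vertex $h$, and any number of blue or blank vertices. One trail $R$ goes from $t$ to $h$ and has no other node or red vertex. The other trails, called *strands*, join two nodes and have no node in their interior. We require that the multigraph of nodes and strands be connected, and that at least four strands leave every non-empty set of blank nodes.

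By (b), there is a red vertex. Cutting an Euler trail at the first one gives a scheme. Call a scheme *optimal* if it has as many nodes as possible, and let $\sigma_h$ be the strand at $h$.

Rerouting $R$ may put red vertices in its interior. We then cut $R$ at the first of them, which replaces $h$, and add the rest of $R$ to $\sigma_h$. This does not change the multigraph.

*Claim 1. In an optimal scheme, no strand has a blue interior vertex, and no two strands share an interior vertex.*

Such a vertex could be made a node. This does not decrease any cut, and it creates no loop at a blank node.

*Claim 2. In an optimal scheme, let $x,y$ lie on both $R$ and a strand $\sigma$. Then the part of $R$ between them contains no blue vertex and no vertex of another strand.*

Otherwise, exchange it with the part of $\sigma$ between $x$ and $y$. The new scheme contradicts Claim 1.

*Claim 3. Any scheme can be changed, only enlarging its strands, so that $R$ is a path.*

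While a closed subtrail of $R$ meets a strand, move it into that strand. Suppose that $R$ still repeats a vertex. Take the maximal subtrail of $R-t$ around this vertex that meets no strand. Its vertex set contains a blank vertex and no red one, and two edges leave it. This contradicts (b).

*Claim 4. In an optimal scheme, $\sigma_h$ has no blank interior vertex.*

By Claim 3, we may assume that $R$ is a path. Let $x$ be the first vertex of $R$ on $\sigma_h$. Let $Y$ consist of $h$ and the interior vertices of $\sigma_h$. By Claim 2, $Y$ contains the part of $R$ from $x$ to $h$. By Claim 1, $d(Y)=2$ and $Y$ has no blue vertex. So $Y$ has no blank vertex.

*Claim 5. In an optimal scheme where $R$ is a path, no strand repeats an interior vertex.*

Suppose that $\sigma$ repeats $w$. Then $\sigma\ne\sigma_h$ by Claim 4. Let $Y$ be the vertex set of the part of $\sigma$ from its first to its last blank interior vertex. It has no blue vertex, so $R$ meets $Y$ by (b). By Claim 2, $R$ meets $Y$ in a subpath, say from $x$ to $y$. Thus $d(Y)=4$. As $w$ and $x$ are distinct and blank, (a) shows that $Y$ contains a red vertex $h'$.

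The set $Y$ is 2-edge-connected. Otherwise it splits into two parts joined by at most one edge. Cuts are even, so one part is left by at most two edges, and by (b) it consists of red vertices. But both neighbours of each red vertex of $Y$ lie in $Y$, so at least two edges join this part to the other one.

By Menger's theorem, $Y$ therefore contains a trail from $x$ to $y$ through $h'$. By parity, the remaining edges of $Y$ contain a trail joining the two places where $\sigma$ enters and leaves $Y$. Any leftover closed trails can be spliced into these two trails. Reroute $R$ and $\sigma$ along them. After cutting $R$, the blank vertex $y$ lies on the new $\sigma_h$. This contradicts Claim 4.

Now take an optimal scheme in which $R$ is a path. By Claims 1 and 5, every blue or blank vertex off $R$ is a node. So the new graph is a subdivision of the multigraph of the scheme. It is therefore connected and satisfies (b) for sets without blue vertices. Sets without red vertices are disjoint from $R$, so their cuts are unchanged. Condition (a) is inherited. ∎

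**Lemma 4.3.** *The edges of a sparse graph of maximum degree four can be partitioned into paths $P_1,P_2,\dots$, possibly empty or reduced to a vertex, so that each vertex is of one of two types.*

- *A* crossing *lies on exactly two paths, whose indices have opposite parities.*
- *A* switch *is the last vertex of some $P_j$ and the first vertex of $P_{j+1}$. It lies on exactly one other path $P_{j^*}$, where $j^*<j$ and $j^*\equiv j\pmod2$.*

*Proof.* Each component has an even number of missing degrees, at least four. So we can add dummy edges, allowing loops and parallel edges, to obtain a connected 4-regular multigraph. Subdivide each dummy edge by a red vertex and a blue vertex. Cut one new edge and attach $t$ and $t'$ to its two halves. With the original vertices blank, this is a state.

Apply Lemma 4.2 repeatedly, exchanging the roles of red and blue each time. When no blank vertex is left, the state is a path. We continue along it, each time stopping at the first vertex of the current colour, or at $t'$.

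Every original vertex is coloured by the first path through it. Later it is either crossed by a path of the other colour or ends a path of its own colour. No path traverses a whole dummy edge. Deleting the added vertices therefore leaves paths as required. ∎

### 4.3 Proof of Proposition 3.1

**The spiral.** Take the paths of Lemma 4.3, ignoring the empty ones. Choose $c_j\in\{0,1\}$ with $c_j\ne c_{j^*}$ whenever $P_j$ ends at a switch. For a small $\delta>0$, define linear forms
$$(N_j,M_j)=(y-\delta c_jx,\ x)\quad\text{for odd }j,\qquad (N_j,M_j)=(x-\delta c_jy,\ y)\quad\text{for even }j.$$

We define lines $L_j=\{N_j=o_j\}$ in order. If $P_j$ ends at a switch, then $L_{j+1}$ passes through $L_j\cap L_{j^*}$. Every path $P_j$ that does not start at a switch gets $o_j=r_j\delta^{-j}$, with $r_j\in(1,2)$ generic.

At a switch, the $M_j$-coordinate of $L_j\cap L_{j^*}$ is $\pm(o_j-o_{j^*})/\delta$. By induction, $|o_j|$ has exact order $\delta^{-j}$. In particular, the lines are distinct.

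We claim that the only concurrent triples are the triples $L_{j^*},L_j,L_{j+1}$ of the switches. Suppose that $L_i,L_j,L_l$ are concurrent, with $i<j<l$. Then $P_l$ starts at a switch, since otherwise $o_l$ is generic. Moreover,
$$o_i\det(N_j,N_l)+o_j\det(N_l,N_i)+o_l\det(N_i,N_j)=0.$$
Each determinant has order $1$ for opposite parities and order $\delta$ for equal parities. The last term can only be cancelled if $l=j+1$ and $i\equiv j\pmod 2$. Then $L_i$ is parallel to $L_{j^*}$ and meets it, so $i=j^*$. This proves the claim. It follows that no four lines are concurrent.

Place each vertex at the common point of the lines of its paths. This is the unique solution of a square linear system. It has one equation $N_j(p_v-p_u)=0$ for each edge $uv$ of $P_j$. It also has the equation $N_j=o_j$ at the first vertex of each $P_j$ that does not start at a switch.

**The zigzag.** By Fact 2.1(1) and Lemma 2.3, there is a configuration $p^*$ that uses $O(1)$ points, collapses no edge, and has independent edge equations. Choose a proper edge colouring $\kappa$ with $O(1)$ colours such that $\kappa(e)$ determines the slope of $e$ in $p^*$ and the form $N_j$ of its path.

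Colour the paths with four colours, so that $P_{j^*},P_j,P_{j+1}$ differ at every switch. This is possible because $P_j$ need only differ from three earlier paths.

Fix an edge colour $k$, and signs $\sigma_j=\pm1$ depending only on the colour of $P_j$. There are $O(1)$ such *choices*. Take tiny generic numbers $\alpha_{l,+},\alpha_{l,-}>0$ for each colour $l\ne k$, and put $\alpha_{k,\pm}=0$. Replace the equation of each edge $e=uv$, oriented along $P_j$, by
$$N_j(p_v-p_u)=\sigma_j\,\alpha_{\kappa(e),\pm}\,|M_j(p_v-p_u)|,\tag{1}$$
where $\pm$ is the sign of $\sigma_jM_j(p_v-p_u)$.

By the contraction principle, this system has a solution $p$ close to the spiral. Each edge then has one of $O(1)$ slopes, and the corresponding edge equations are independent.

No edge is collapsed in $p$. To see this, fix the sign $\pm$ of each edge and let the $\alpha_{l,\pm}$ with $l\ne k$ vary. Among the resulting slope assignments is that of an affine image of $p^*$. By Lemma 2.2, a generic solution for generic $\alpha$ collapses no edge. Our solution is generic, because the free offsets $o_j$ are generic and form coordinates on the solution space.

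Consequently, $\sigma_jN_j$ increases strictly along each edge of $P_j$ whose colour is not $k$. It is constant on the edges of colour $k$, which form a matching.

**Conclusion.** Give two edges the same final colour if they have the same slope for every choice. Let $e=uv$ be an edge of $P_l$, and let $w\ne u,v$. By Lemma 2.2, it suffices to find a choice for which $w$ is off the line of $e$. Take $k=\kappa(e)$, so that this line is a level set of $N_l$.

- If $w$ lies on $P_l$, monotonicity gives $N_l(p_w-p_u)\ne0$, since the edges next to $e$ do not have colour $k$.
- If $w$ is off $L_l$ in the spiral, it stays off the line of $e$.
- Otherwise, $w$ is a crossing of two paths $P_a,P_b$, and $P_a,P_b,P_l$ are the three paths of a switch $s\ne w$. Write $N_l=\mu N_a+\nu N_b$, with $\mu\nu\ne0$. Then
$$N_l(p_w-p_u)=\mu N_a(p_w-p_s)+\nu N_b(p_w-p_s)+N_l(p_s-p_u).$$
By (1), we can choose $\sigma_a,\sigma_b,\sigma_l$ so that all three terms are non-negative. The first two do not both vanish, since $w$ has at most one edge of colour $k$.

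Finally, the vertices are distinct, because no edge is collapsed and no vertex lies on a non-incident edge. ∎

## 5 Blocks

### 5.1 Motivation

A $TK_4$ drawn with straight sides satisfies one redundant equation, whatever the positions of the subdividing vertices. Three of them account for all the redundancy in a block, and the other slopes can then be varied freely.

We construct two configurations. In the first, the subdividing vertices are in the correct order, but far-away vertices may coincide. In the second, Proposition 3.1 separates the far-away vertices, but the order may be wrong. Order is an open condition and separation is a generic one, so a perturbation of the first configuration has both properties.

Throughout, $H$ is a block with vertex set $V$ and apex $z$.

### 5.2 Three subdivisions of $K_4$

**Lemma 5.1.** *Let $B$ be a $TK_4$ in a graph of maximum degree four, and let $K\ge1$. Suppose that there is no path $P$, meeting $B$ exactly in its ends, for which $B\cup P$ contains a $TK_4$ with at most $|B|-K|P|$ edges. Then $B$ has a set $A$ of at most eight* anchors, *including the corners, such that*
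$$\operatorname{dist}_{B/A}(b,b')\le O(K)\operatorname{dist}(b,b')\qquad\text{for all }b,b'\in B.$$
*Here $B/A$ is $B$ with the anchors identified.*

*Proof.* It suffices to bound $\operatorname{dist}_{B/A}(b,b')$ by $O(K)|P|$ when $P$ joins $b$ to $b'$ outside $B$.

Suppose first that neither end is a corner. If $b$ and $b'$ lie on the same side, then $P$ can replace the part between them. Otherwise, $B\cup P$ contains a $TK_4$ that omits the part of a side between $b$ and a corner. If the two sides share a corner, use that one; if not, either end of the side of $b$ will do. The same holds for $b'$. In both cases the hypothesis gives the bound.

A corner $c$ has at most one edge outside $B$. Among the paths outside $B$ from $c$ to a non-corner of $B$, take a shortest one, if any, and make its end $a_c$ an anchor. If $P$ is any such path, ending at $b\ne a_c$, then $a_c$ and $b$ are joined outside $B$ by a path of length at most $2|P|$. The first case applies. ∎

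**Lemma 5.2.** *There is a constant $c>0$ such that every $Y\subseteq V$ with $d(Y)<c|Y|$ contains a $TK_4$. If $Y$ has radius $r$, it contains one with $O(r)$ edges.*

*Proof.* Suppose that $Y$ has no $TK_4$ and $|Y|\ge3$. By Fact 2.1(6), adding $d(Y)/2-3$ edges turns it into a 2-tree. At most $2d(Y)$ vertices of $Y$ meet an added edge or an edge leaving $Y$. Call them *bad*. The other vertices have the same four neighbours in $H$ and in the 2-tree.

In a 2-tree, every neighbourhood induces a tree. Consider a vertex $v$ with no bad vertex nearby. Its neighbourhood is not a star: a leaf would then have no way to connect a third neighbour to $v$ or to the centre. So it is a path $a,b,b',a'$. For the same reason, applied to $a$, the fourth neighbour of $b$ is adjacent to $a$ and not to $b'$. Thus the strip $a,b,v,b',a'$ extends, and it keeps extending until it comes near a bad vertex.

Strips in $H$ are short, so every vertex of $Y$ is within distance $O(1)$ of a bad one. Hence $|Y|=O(d(Y))$.

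For the second assertion, apply Lemma 5.1 with $K=1$ to a smallest $TK_4$ in $Y$. ∎

**Lemma 5.3.** *If $k_0$ is large enough, $H$ contains three $TK_4$'s $B_1,B_2,B_3$ with induced sides, and sets $Z_i\supseteq V(B_i)$ called* zones, *with the following properties.*

1. *The sets $Z_1,Z_2,Z_3,\{z\}$ are pairwise at distance at least three.*
2. *Suppose that at most four of the edges leaving $Y$ lie outside $B_1\cup B_2\cup B_3$. Then, for $Y$ or for its complement, every component with at least two vertices lies in a zone.*
3. *One of the following holds.*
   - *(Long case.) Each $B_i$ satisfies the conclusion of Lemma 5.1 with $K=O(1)$, and $Z_i$ is its neighbourhood of radius $O(1)$. The sizes $|B_j|$ are at most a constant times the distances between $B_1,B_2,B_3,z$.*
   - *(Short case.) Each $|B_i|$, each $d(Z_i)$ and the treewidth of each $Z_i$ is $O(1)$.*

*Proof.* Fix $M$ with $M^{-1/3}<c$. Call $Y\subseteq V\setminus\{z\}$ *lean* if $|Y|\ge M$ and $d(Y)\le|Y|^{2/3}$. Lean sets contain a $TK_4$. Let $M_1$ be a much larger constant.

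**Long case: some minimal lean set $\Omega$ has $n\ge M_1$ vertices.** By minimality,
$$d(Y)>|Y|^{2/3}\quad\text{for all }Y\subsetneq\Omega\text{ with }|Y|\ge M.\tag{2}$$

Let $\delta>0$ be a small constant. Choose $B_1,B_2,B_3$ in turn, each with the fewest edges subject to
$$\operatorname{dist}(B_i,S_i)\ge\delta(\log n+|B_i|),\qquad\text{where }S_i=(V\setminus\Omega)\cup\bigcup_{j<i}V(B_j).$$

We show that this is possible with $|B_i|\le C\log n$, where $C$ does not depend on $\delta$. Remove from $\Omega$ the vertices within distance $\delta(C+1)\log n$ of $S_i$. For small $\delta$, the remaining set $\Omega'$ has at least $n/2$ vertices and $d(\Omega')\le n^{0.95}$.

Carve $\Omega'$ into balls. Grow each ball inside the uncarved part until the number of its edges to the rest of that part is at most $c/4$ times its size. The radii are $O(\log n)$, and the cuts of the balls sum to less than $c|\Omega'|$. Lemma 5.2, applied to a suitable ball, gives the required $TK_4$.

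By minimality, the sides of $B_i$ are induced. Lemma 5.1 applies with $K=1/\delta$, because a shortcut $P$ decreases the distance to $S_i$ by at most $|P|$. In particular, every ball of radius $r\ge1$ in $H$ contains $O(r)$ vertices of the $B_i$. Let $Z_i$ be the neighbourhood of $B_i$ of radius $\rho$, a large constant. For large $M_1$, properties 1 and 3 hold.

Let $Y$ be as in property 2, so that $d(Y)=O(\log n)$. Passing to the complement if necessary, assume that $m=|Y\cap\Omega|\le n/2$. If $m\ge M$, then (2) gives
$$m^{2/3}+(n-m)^{2/3}\le n^{2/3}+2d(Y).$$
Hence $m=O(\log^{3/2}n)$.

A component of $Y$ that avoids the $B_i$ is left by at most four edges, so it is a single vertex. Suppose that a component meets $B_i$ and is not contained in $Z_i$. Take a vertex $y$ of it at distance $\rho+1$ from $B_i$. Let $b_r$ be the size of the ball of radius $r$ around $y$ inside $Y$. For $M\le r\le\frac\delta2\log n$, this ball lies in $\Omega$, and (2) gives
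$$4(b_{r+1}-b_r)\ge b_r^{2/3}-4-\varepsilon_r,$$
where $\varepsilon_r=0$ for $r\le\rho$ and $\varepsilon_r=O(r)$ always.

Thus $b_r$ grows cubically up to $r=\rho$. If $\rho$ is large, $b_r^{2/3}$ then dominates $\varepsilon_r$, and the cubic growth continues. So $m$ is at least a constant times $\log^3n$, a contradiction.

**Short case: every minimal lean set has fewer than $M_1$ vertices.** Then every lean set contains a $TK_4$ on fewer than $M_1$ vertices. A smallest one has induced sides.

Put $j=20M_1$. Let $w$ be a much larger constant, and let $k_0$ be the treewidth given by Fact 2.1(4). Choose $\Omega\subseteq V\setminus\{z\}$ minimal subject to $d(\Omega)\le j$ and treewidth at least $k_0$. Let $W\subseteq\Omega$ be the set given by that fact, and write $\|Y\|=d(Y)+|Y\cap W|$.

Let $\operatorname{cl}_l(S)$ be the union of the connected sets $Y$ that meet $S$ and have $\|Y\|\le l$. Apply Fact 2.1(5), with a new vertex $s$ joined to $W$. It shows that $\operatorname{cl}_l(S)$ is a union of at most $4^l|S|$ such sets.

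Let $S_1$ be the set of vertices of $\Omega$ with a neighbour outside $\Omega$. Given $S_i$, consider $\Omega\setminus\operatorname{cl}_{2j+20}(S_i)$. Its cut is bounded independently of $w$, and it contains all but boundedly many vertices of $W$. So it is lean. Let $B_i$ be a smallest $TK_4$ in it, and put $S_{i+1}=S_i\cup V(B_i)$ and $Z_i=\operatorname{cl}_j(V(B_i))$.

Since $\|\cdot\|$ is subadditive, the zones are at distance at least three from each other and from $S_1$. This gives property 1. Each zone is a union of $O(1)$ proper subsets of $\Omega$ with cut at most $j$. These have treewidth less than $k_0$, which gives property 3.

Finally, a set $Y$ as in property 2 has $d(Y)\le j/2$. Passing to the complement if necessary, we have $\|Y\|\le j$. A component of $Y$ that meets $B_i$ lies in $Z_i$, and any other component is a single vertex. ∎

Vertices outside the zones are called *far*.

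### 5.3 Hubs

Straightening $B_i$ may create further redundancy inside $Z_i$. We avoid this by an extremal choice.

**Definition 5.4.** A *hub* in $Z_i$ is a subgraph of $H[Z_i]$ that subdivides a graph with $v\ge2$ vertices and at least $2v-2$ edges. We call these vertices *joints*, the subdivided edges *rods*, and the subdividing vertices *beads*. We require that every rod with a bead be a subpath of a side of $B_i$.

Since the sides are induced, no two rods have the same ends. The graph $B_i$ is a hub. Every hub has a bead, because $H$ is a block.

Let $D_i$ be a hub in $Z_i$ with the fewest beads and, subject to this, the most joints. Let $J_i$ be its set of joints. Edges outside $D_1\cup D_2\cup D_3$ are *free*, and $d'(Y)$ counts the free edges leaving $Y$.

**Lemma 5.5.**

1. *Four free edges leave $J_i$, none lies inside it, and each joint meets at most two of them.*
2. *If $Y\subseteq Z_i\setminus J_i$ is non-empty, then $d'(Y\cup J_i)>4$. In particular, $d'(Y)>0$.*
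3. *If moreover $|Y|\ge2$ and the beads of $Y$ lie on one rod, then $d'(Y)\ge4$.*
4. *Suppose that $Y$ contains all or none of each $J_i$, and that $d'(Y)\le4$. Then $Y$ or its complement is a single far vertex or lies in $Z_1\cup Z_2\cup Z_3$.*

*Proof.* (1) Otherwise, by adding a free edge or deleting a joint if necessary, we find a hub with $v$ joints and at least $2v-1$ rods, all of whose beads are beads of $D_i$. Deleting a rod with a bead contradicts the choice of $D_i$.

(2) Otherwise, make the vertices of $Y$ joints and add the free edges inside $Y\cup J_i$. This gives a hub with fewer beads, or with the same beads and more joints.

(3) This is clear if $Y$ has no bead. Otherwise, suppose that $d'(Y)\le2$. Take $Y$, its free edges, and the part of the rod between its extreme beads. With $Y$ as the set of joints, this is a hub with fewer beads.

(4) Every hub edge leaving $Y$ belongs to some $B_i$. By Lemma 5.3(2), we may assume that each far vertex of $Y$ is isolated in $Y$. Such a vertex accounts for four free edges. By (1) and (2), $Y$ then contains nothing else. ∎

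By part 4, parts 2 and 3 remain true if $Y$ also contains one far vertex. The joints with free edges are called *ports*.

We now reduce $H$ in three steps.

**Clusters.** A *cluster* is a maximal subset of some $Z_i\setminus J_i$ with $d'=2$. Each bead lies in a cluster. By submodularity and Lemma 5.5(2), the clusters are disjoint, each is connected by its free edges, and no free edge joins two of them.

Keep only the free edges, identify each $J_i$ to a vertex $o_i$, and replace each cluster by an edge. By Lemma 5.5, the resulting 4-regular multigraph $\Gamma_1$ is 4-edge-connected.

**Pockets.** A *pocket* is a maximal set of vertices of $\Gamma_1$ that lies in one zone and is left by four edges. By submodularity, the pockets are disjoint. By Lemma 5.5(2), each $\{o_i\}$ is a pocket.

Contracting the pockets gives a 4-regular graph $\Gamma_2$. By Lemma 5.5(4), its only cuts with at most four edges are those around single vertices.

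**Splitting.** Let $t_i$ be a port of $D_i$ with the most free edges. Form $\Gamma_3$ by splitting $o_i$ into two adjacent vertices $t_i$ and $o_i'$. The first keeps the edges of the port $t_i$, and the second takes the others.

The graph $\Gamma_3$ has maximum degree four and is sparse. Indeed, let a set $Y$ have image $\bar Y$ in $\Gamma_2$. The number of edges that $Y$ spans is $2|Y|-d(\bar Y)/2$, minus at least one for each $o_i\in\bar Y$ that lies in $Y$ twice or has all its neighbours in $\bar Y$. This settles the case $d(\bar Y)\ge6$ and the case $|\bar Y|=1$. Otherwise $\bar Y$ omits at most one vertex, and we use that the $o_i$ are pairwise at distance at least three.

### 5.4 The first configuration

To *fold* a path onto a rooted path is to send its $k$-th vertex, counted from the nearer end, to the $k$-th node.

**Lemma 5.6.** *There are a rooted tree $T$ of degree $O(1)$ and a map $\tau$ from $V$ to its nodes with the following properties.*

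1. *Adjacent vertices, and the two ends of a rod, go to nodes at distance $O(1)$. The apex and its neighbours go to the root.*
2. *The zone $Z_i$ goes to the subtree $T_i$ below the $i$-th child of the root, with $O(1)$ of its vertices per node.*
3. *The beads of each rod form at most five consecutive groups. Each group is folded onto its own* ray, *a pendant path of $T$ attached to the lowest common ancestor of the nodes of the ends of the rod. The ends of rods with beads are not mapped to rays.*

*Proof.* In the short case, apply Fact 2.1(3) to $Z_i$. Send $B_i$ and the boundary vertices of $Z_i$ to the top of $T_i$. Move the $O(1)$ beads to rays, and send all far vertices to the root.

In the long case, whenever an anchor is a bead, add the ends of its rod to the anchors. Send the anchors that are not beads to the top of $T_i$. Suppress the beads of $B_i$ and delete these anchors. Fold each of the $O(1)$ remaining paths onto a new path hanging from the top of $T_i$.

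Start a new group of beads at each anchor, and fold the groups onto rays. Send every other vertex of $Z_i$ to the node of a nearest vertex of $B_i$. Send $z$ and its neighbours to the root.

By Lemma 5.3(3), this partial map is $O(1)$-Lipschitz for the distance in $H$. It extends to $V$ with the same integer constant, one vertex at a time, because pairwise intersecting balls in a tree have a common node. ∎

Let $h(x)$ be the depth of a node $x$, and put $c(\mathrm{root})=0$. For a node outside the rays, put $c(x)=c(\mathrm{parent})+\lambda^{h(x)-1}\gamma_x$. For all nodes of the ray of the $g$-th group of a rod $yy'$, put $c(x)=p_y+\kappa(p_{y'}-p_y)$, where $\kappa$ is close to $g/6$. Define
$$p_v=\begin{cases}c(\tau v)\mp\lambda^k\zeta_v\,(p_{y'}-p_y)&\text{if }v\text{ is a bead of }yy'\text{ at the }k\text{-th node of its ray},\\ c(\tau v)+\lambda^{h(\tau v)}\xi_v&\text{otherwise.}\end{cases}\tag{3}$$
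The minus sign is used for the first half of the group, and the plus sign for the second half.

The vectors $\gamma,\xi$ and the positive numbers $\kappa,\zeta$ come from one generic pool of size $O(1)$, common to all blocks. The number $\lambda>0$ is generic and small. For a large constant $L$, we impose the following rules.

- Nodes or rays within distance $L$ use different variables. So do vertices whose nodes are within distance $L$, unless both are far and they are non-adjacent in $\Gamma_2$.
- Each $T_i$ and each $Z_i$ has its own variables, and joints share no variable with other vertices.
- The top nodes of the $T_i$, the ports, the apex and its neighbours have variables that are used nowhere else in the block. The last five variables are the same in all blocks.

A bounded pool suffices, even if we want a list of $O(1)$ options for each vertex. Every edge is parallel to one of $O(1)$ expressions in the variables, so $p$ uses $O(1)$ slopes.

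Call a vertex $w$ and a non-incident edge $uv$ *exceptional* if $w$ and one of $u,v$ are far and non-adjacent in $\Gamma_2$.

**Lemma 5.7.** *In $p$, no edge is collapsed, the joints are distinct, and the rods with beads lie on distinct lines. No vertex lies on a non-incident edge, unless the pair is exceptional.*

*Proof.* Let $\lambda\to0$. At scale $\lambda^{h(x)}$, the centres of the children of $x$ differ from each other and from the vertices mapped to $x$. So the vertices within $O(\lambda^{h(x)})$ of $c(x)$ are exactly those mapped to $x$ or below it. With the rules, this shows that the joints are distinct and that no edge is collapsed.

Let $yy'$ be a rod with beads, and let $w\ne y,y'$ be an end of another one. One of $y,y'$ has a variable that occurs in neither of the other two points. So the three points are not collinear.

Now let $w$ and $uv$ be non-exceptional. Let $x$ be the lowest common ancestor of $\tau u$ and $\tau v$. If $w$ lies on the segment $uv$, then $\tau w$ is $x$ or lies below $x$.

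Suppose that $\tau w$ is at bounded distance from $x$. For large $L$, all the variables involved are distinct. The three points are then generic, except that beads lie on their rods. They are collinear only if they belong to one rod. In that case $uv$ is an edge of the rod, and (3) puts the beads in the correct order.

Suppose instead that $\tau w$ is far below $x$. Let $x'$ be its ancestor at a fixed distance below $x$, deeper than all the nodes that enter into $p_u$ and $p_v$.

If $x'$ is not on a ray, the new variable $\gamma_{x'}$ keeps $c(x')$ at distance of order at least $\lambda^{h(x')-1}$ from the line $uv$. So $w$ is off this line.

If $x'$ is on a ray, then $c(x')$ is off the line $uv$ by genericity, unless $uv$ is an edge of the rod of that ray. The relevant determinant has bounded degree in $\lambda$ after rescaling. So $c(x')$ is at distance at least $\lambda^{h(x)+O(1)}$ from the line, and again $w$ is off it. Finally, let $uv$ be an edge of that rod. Then $w$ is either a bead, in the correct order, or is displaced from the rod by a multiple of $\xi_w$, which is not parallel to it. ∎

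We now fix the variables of the nodes, rays and joints. This fixes a *template* for each hub. Let $\mathcal W$ be the vector space of configurations in which:

- the joints of each hub form a homothetic, possibly collapsed, copy of the template;
- each bead lies on the corresponding line.

All hub edges satisfy their equations on $\mathcal W$. From now on, the equations of the free edges are regarded as equations on $\mathcal W$.

### 5.5 The second configuration

**Lemma 5.8.** *The free edges can be given $O(1)$ slopes so that their equations are independent and have a solution with the following properties. No hub is collapsed, the far vertices are distinct, and $w$ is off the line of $uv$ for every exceptional pair.*

*Proof.* Colour $\Gamma_3$ by Proposition 3.1, and refine the colouring so that each edge at a vertex $o_i'$ has its own colour.

Attach a point $o_i'$ to the template of $D_i$. If $D_i$ has only one port besides $t_i$, take that port. Otherwise take a generic point; the other ports then have one free edge each. Give the edge $o_i't_i$ the slope of the segment $o_i't_i$ in the template. In the second case, give each other edge at $o_i'$ the slope of the segment from $o_i'$ to its port.

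The ports have their own variables, so these slopes are algebraically independent. Give the remaining colours generic slopes. No edge of $\Gamma_2$ is then parallel to a rod.

A homothetic copy of the template is determined by the points $o_i'$ and $t_i$, subject to the equation of the edge $o_i't_i$. Each port lies on the line through $o_i'$ or $t_i$ prescribed for its edge. So $D_i$ can be replaced by the edge $o_i't_i$ in the linear system.

*Pockets.* A pocket $Y$ spans $2|Y|-2$ edges of $\Gamma_1$, and each non-empty subset $Y'$ spans at most $2|Y'|-2$. By Fact 2.1(2), generic slopes make the equations of these edges independent. They then say exactly that $Y$ is a single point. By Lemma 2.3, $O(1)$ generic slopes are enough.

*Clusters.* Choose a path through a cluster, joining its two outgoing edges. Call the other free edges of the cluster *leftover*. They form components with even degrees. Choose the path to maximise the number of leftover edges in components that contain a bead.

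We claim that every leftover component contains a bead. Call a vertex of the path *good* if it is a bead or lies in such a component. Suppose that a component without beads meets the path on both sides of a good vertex. Reroute the path through that component, between their first and last common vertices. The released part of the path joins a component with a bead, a contradiction.

So each component without beads meets the path within one maximal run of vertices that are not good. Such a run, together with its components, would be a set of non-hub vertices left by only two edges of $H$. This proves the claim.

Give the path and the two outgoing edges the slope of the corresponding edge of $\Gamma_1$. Their equations amount to the equation of that edge, together with the condition that the path lies on its line. The beads on the path are then determined. Every other vertex of the cluster has half as many unknown coordinates as leftover edges.

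To apply Fact 2.1(2), pass to the homogeneous system, in which all the lines go through the origin. Let $Y$ be connected by leftover edges. Collapsing $Y$ leaves $f\in\{0,1,2\}$ degrees of freedom for its common point. We need at least $2f$ leftover edges to leave $Y$.

If $f=2$, then $Y$ has no bead and no vertex of the path, so this holds. If $f=1$, then $Y$ is not a whole component, since each component contains a bead and meets the path. So it holds again. By Lemma 2.3, $O(1)$ slopes on the leftover edges determine the cluster uniquely.

The whole system thus reduces to that of $\Gamma_3$, and Proposition 3.1 gives the result. Note that every edge of $H$ at a far vertex has the slope of the corresponding edge of $\Gamma_3$. ∎

**Lemma 5.9.** *If each free edge has its own generic slope, then some solution collapses no free edge and no hub.*

*Proof.* By Lemmas 2.2 and 5.8, the equations are independent, and a generic solution collapses no hub. Let $\mathcal K$ be the set of free edges that it collapses. Let $\mathcal W'\subseteq\mathcal W$ be the subspace on which $\mathcal K$ is collapsed. Each free edge outside $\mathcal K$ has a generic slope, and so lowers the dimension of $\mathcal W'$ by exactly one. By independence, $\mathcal W'$ has codimension $|\mathcal K|$.

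Let $Y$ be a component of $\mathcal K$. It is also collapsed in the solution of Lemma 5.8. So it contains at most one far vertex, meets at most one zone, and contains at most one joint.

To bound the codimension from below, fix all joints at the origin. Let $u$ be the number of unknown coordinates in $Y$. Collapsing $Y$ imposes $u-f$ conditions, where $f$ is the freedom of the common point. The number of free edges inside $Y$ is $u-(d'(Y)-a)/2$. Here $a$ counts the free edges at the joint of $Y$, and is zero if there is none. We check that $d'(Y)-a>2f$.

- If $Y$ has no bead and no joint, then $f=2$ and $d'(Y)\ge6$.
- If $Y$ has no joint and has beads of exactly one rod, then $f=1$, and Lemma 5.5(3) applies.
- If $Y$ has no joint and has beads of several rods, their lines are distinct and concurrent. So $f=0$, and $d'(Y)>0$.
- If $Y$ has a joint $b$, then $f=0$. By Lemma 5.5(2), the set $Y\setminus\{b\}$ sends more free edges out of $Y\cup J_i$ than into $J_i$. This gives $d'(Y)>a$.

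Summing over the components, the codimension exceeds $|\mathcal K|$ unless $\mathcal K$ is empty. ∎

### 5.6 Proof of Proposition 3.3

For $p\in\mathcal W$, consider the linear forms
$$q\longmapsto\det(p_v-p_u,\ q_v-q_u)$$
on $\mathcal W$, one for each free edge $uv$. By Lemma 5.9, they are independent for some $p$ with no collapsed hub. So some maximal minor is a non-zero polynomial in $p$.

Each template can be translated and scaled independently by changing its variables. The minor therefore stays non-zero when the joints are placed as in (3). It has degree at most four in the position of each other vertex. By Lemma 2.3, we can choose the remaining variables in (3) from their lists so that it does not vanish. The first configuration then has independent equations for its own slopes.

Put two free edges, possibly from different blocks, in the same *class* if they have the same slope in the first configuration and the same colour in Lemma 5.8. There, we number the slopes of each block and use these numbers as colours. There are $O(1)$ classes.

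Perturb the slope of each class slightly, to a value that is generic over $F$ and over all earlier choices. By Lemma 2.2, the equations stay independent, and they have a generic solution close to the first configuration.

By Lemma 5.7, this solution collapses no edge and has no vertex on a non-incident edge, except perhaps for exceptional pairs. The slopes of Lemma 5.8 are constant on the classes of each block. So Lemma 2.2 excludes the exceptional pairs too. We obtain drawings of all the blocks with $O(1)$ slopes in total.

The edges at the apexes are free, so their slopes are transcendental over $F$. In the first configuration, the four neighbours of the apex have their own variables. Hence no other vector $p_w-p_z$ is parallel to an edge at an apex, and this persists under a small perturbation. This proves part 1.

Since the equations are independent, we can prescribe arbitrary right-hand sides for the four edges at $z$, and zero for all other edges. Translating $z$ to the origin gives part 2. ∎
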